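# The blocks of the category of weight modules of a semisimple Lie algebra

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $\mathfrak g$ be any complex semisimple Lie algebra. We determine every block of the category of finite length generalized weight $\mathfrak g$-modules with finite-dimensional weight spaces. There is no restriction on the central character, the support or the growth of multiplicities. We construct a quiver with relations from twisted Soergel bimodules and the arrangement of non-integral roots. All blocks arise from it by idempotent truncation and, at singular central characters, by taking invariants of a finite group.

## 1. Introduction

Fix a Cartan subalgebra $\mathfrak h\subset\mathfrak g$. Let $\mathcal W$ be the category of finite length $\mathfrak g$-modules that are direct sums of finite-dimensional generalized weight spaces $M^\kappa$. Its simple objects were classified by Mathieu [Ma], following Fernando [Fe] and Futorny. The next problem is to describe the category itself.

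### 1.1. Previous results

- Blocks of *cuspidal* modules, on which all root vectors act bijectively, exist only in types A and C. They were determined in [BKLM, GS2] for weight modules, and by Mazorchuk and Stroppel [MS1, MS2] for generalized weight modules.
- Grantcharov and Serganova treated modules with *bounded* multiplicities for $\mathfrak{sp}_{2n}$ [GS1], and for $\mathfrak{sl}_n$ at singular or non-integral central characters [GS3].
- Soergel [So1] described the subcategory $\mathcal O$ attached to *one* Borel subalgebra.
- In *type A*, $\mathcal W$ is a Serre subcategory of the category of Gelfand–Tsetlin modules, which is governed by KLRW algebras (see [SW]).
- In general type, Boixeda Alvarez and Morton-Ferguson [BM] treat *trivial central character and support in the root lattice*. They show that a derived version of this category is Koszul dual to the Kazhdan–Laumon category $\mathcal O$.

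We describe the whole abelian category $\mathcal W$, in every type.

### 1.2. Notation

Let $\Delta\supset\Delta^+$ be the roots, $W$ the Weyl group, $Q$ the root lattice and $\omega_1,\dots,\omega_r$ the simple roots. A Weyl chamber $C$ determines a Borel subalgebra $\mathfrak b_C$ and a half sum of roots $\rho_C$. Let $C_+$ be the dominant chamber and $\rho=\rho_{C_+}$. Let $L_C(\kappa)$ be the simple module of $\mathfrak b_C$-highest weight $\kappa-\rho_C$.

Let $\mu\in\mathfrak h^*$ be antidominant, that is, $\langle\mu,\alpha^\vee\rangle\notin\mathbb Z_{>0}$ for $\alpha\in\Delta^+$. Let $\Delta'$ be its integral root system, with positive roots $\Delta'\cap\Delta^+$. Let $W'$ be the Weyl group of $\Delta'$, with length function $\ell$ and longest element $w_0$. Let $\Gamma\subset W'$ be the stabilizer of $\mu$.

Write $\mathcal W_\mu\subset\mathcal W$ for the subcategory of modules with composition factors $L_C(w\mu)$, where $w\in W'$ and $C$ is arbitrary. It is a direct summand of $\mathcal W$ (§2).

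Let $\xi_1,\dots,\xi_r\in\mathfrak h$ be dual to the $\omega_k$, and put
$$S=\operatorname{Sym}(\mathfrak h\oplus\mathfrak h)=\mathbb C[\xi_1,\dots,\xi_r,\xi_1',\dots,\xi_r'].$$
The generators have degree 2, and $\Gamma$ acts on the primed ones. The algebra $S^\Gamma$ acts centrally on $\mathcal W_\mu$. The variable $\xi_k$ acts on $M^\kappa$ by $\xi_k-\kappa(\xi_k)$. The primed variables are coordinates on $\mathfrak h^*$ centred at $\mu$, and Harish-Chandra's isomorphism identifies $\mathbb C[[\xi']]^\Gamma$ with the completed centre of $U(\mathfrak g)$.

### 1.3. The algebra

Put $R=\operatorname{Sym}(\mathfrak h^*)$, with $\mathfrak h^*$ in degree 2. For $v,x\in W'$, let $B_v$ be the self-dual indecomposable Soergel bimodule of $W'$. Let $R_x$ be $R$ with right action $1\cdot f=x(f)$. For a chamber $C$, let $x_C\in W'$ be the element such that $x_C^{-1}C$ is dominant for $\Delta'$. Put
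$$B_{C,w}=R_{x_C}\otimes_R B_{x_C^{-1}w}\qquad(w\in W').$$

A *region* is a chamber of the real hyperplane arrangement of $\Delta\setminus\Delta'$. Let $n(D,D')$ be the number of its hyperplanes separating the regions $D$ and $D'$. Let $c(D,D',D'')\in R$ be the product of the positive non-integral roots separating $D'$ from both $D$ and $D''$.

Let $I$ be the finite set of pairs $i=(D_i,B_i)$, where $D_i$ is a region and $B_i$ is the isomorphism class of some $B_{C,w}$ with $C\subset D_i$. Define a graded algebra $E=\bigoplus_{i,j}E(i,j)$ by
$$E^m(i,j)=\operatorname{Hom}^{m-n(D_i,D_j)}_{R\otimes R}(B_i,B_j),\qquad gf=c(D_i,D_j,D_k)\cdot(g\circ f)$$
for $f\in E(i,j)$ and $g\in E(j,k)$. Here $c$ acts by left multiplication.

Form the quiver $\mathsf Q$ with vertex set $I$ and an arrow $a_f:i\to j$ of degree 1 for each $f$ in a basis of $E^1(i,j)$. Put $\partial=\sum_f f\otimes a_f$.

**Definition.** The algebra $A$ is the quotient of $S\otimes\mathbb C\mathsf Q$ by the coefficients, in a basis of $E^2$, of the equation
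$$\partial^2=\sum_{i\in I}\sum_{k=1}^r\Big((\omega_k\cdot\mathrm{id}_i)\otimes\xi_ke_i-(\mathrm{id}_i\cdot\omega_k)\otimes\xi_k'e_i\Big).\tag{1}$$
Here $e_i$ is the idempotent at $i$.

For a graded algebra $\Lambda$, write $\Lambda\text{-nil}$ for the category of finite-dimensional ungraded modules killed by all elements of large degree.

A *commuting set* is a linearly independent set $\Sigma\subset\Delta$, possibly empty, whose root vectors $X_\sigma$ commute. A simple module is *$\Sigma$-null* if some $X_\sigma$ acts locally nilpotently on it. Otherwise it is *$\Sigma$-finite* if its multiplicities are bounded on each coset of $\mathbb Z\Sigma$, and *$\Sigma$-infinite* if they are not. For $L_C(w\mu)$ these conditions can be read from the Kazhdan–Lusztig character formula.

### 1.4. Results

**Main Theorem.**

1. *If $\mu$ is regular, there is an $S$-linear equivalence $\mathcal W_\mu\simeq A\text{-nil}$. The module $L_C(w\mu)$ corresponds to the vertex $(D,B_{C,w})$, where $C\subset D$.*

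2. *For any antidominant $\mu$, let $e$ be the sum of the idempotents of the vertices $(D,B_{C,w})$ with $x_C^{-1}w$ shortest in $x_C^{-1}w\Gamma$. There is an action of $\Gamma$ on the graded algebra $eAe$ that is semilinear over $S$ and trivial modulo $(\xi'_1,\dots,\xi'_r)$. For any such action, put $A_\mu=(eAe)^\Gamma$. Then there is an $S^\Gamma$-linear equivalence*
$$\mathcal W_\mu\simeq A_\mu\text{-nil}.$$

3. *Every block of $\mathcal W$ is equivalent to a block of*
$$e_{\rm fin}\big(A_\mu/A_\mu e_\infty A_\mu\big)e_{\rm fin}\text{-nil}$$
*for some $\mu$ and commuting set $\Sigma$. Here $e_{\rm fin}$ and $e_\infty$ are the sums of the idempotents of the $\Sigma$-finite and $\Sigma$-infinite vertices. The pair $(\mu,\Sigma)$ is obtained from Mathieu's description of any one simple module of the block. The equivalence respects the operators $\xi_k$ and the centre of $U(\mathfrak g)$.*

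Weight modules are obtained by setting $\xi=0$. Modules with a central character are obtained by replacing $A_\mu$ with $eAe/(\xi')$. The action of $\Gamma$ in (2) is characterized up to conjugacy rather than by a formula. It is needed only when a singular central character acts non-semisimply.

**Corollary.**

(a) *Every block of $\mathcal W$ is equivalent to $\Lambda\text{-nil}$ for a non-negatively graded algebra $\Lambda$ with semisimple degree zero part. For fixed $\mathfrak g$ there are only finitely many blocks up to equivalence.*

(b) *The category $\mathcal W_\mu$ depends only on the reflection groups $W\supset W'\supset\Gamma$. In particular, for integral weights with matching stabilizers, the categories $\mathcal W_\mu$ of $\mathfrak{so}_{2n+1}$ and $\mathfrak{sp}_{2n}$ are equivalent.*

(c) *For regular $\mu$, the weight modules in $\mathcal W_\mu$ having a central character are described by the quadratic relations $\partial^2=0$.*

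**Example.** Let $\mathfrak g=\mathfrak{sl}_2$, with $\mu$ regular integral. The quiver is $R\rightleftarrows B_s\rightleftarrows R_s$. Relation (1) says that both loops along the left edge equal $\xi-\xi'$, and both loops along the right edge equal $\xi+\xi'$. Truncating to an end vertex gives $\mathbb C[\xi,\xi']$, which describes the cuspidal block.

**Example.** Let $\mathfrak g$ be arbitrary and $\Delta'=\emptyset$. The vertices are the Weyl chambers, with one arrow in each direction across each wall. The loop at $C$ through a wall equals $\pm(\varpi-\varpi')$, where $\varpi$ is the corresponding fundamental coweight of $C$. For chambers at distance two, the paths of length two between them sum to zero.

**Method.** We identify $E$ with an equivariant Ext algebra (§4), using the version of Soergel's functor due to Lusztig and Yun [LY]. We then exclude higher terms in the relations by a Galois symmetry, in the tradition of Deligne, Sullivan and [BGS]. Monodromies may have infinite order, so we construct this symmetry with ultraproduct coefficients (§5); see [It] for another use of such coefficients. The shape of (1) resembles the deformations in [BLPPW].

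## 2. Reduction to the categories $\mathcal W_\mu$

We use the following results of [Fe, Ma].

- On a simple $L\in\mathcal W$, each root vector acts injectively or locally nilpotently. The roots $\alpha$ for which both $X_{\pm\alpha}$ are injective are the roots of the Levi factor of a parabolic $\mathfrak l\oplus\mathfrak u$. The parabolic can be chosen so that $L^{\mathfrak u}$ is a simple cuspidal $\mathfrak l$-module, and it determines $L$.
- There are finitely many simple modules with a given central character and support in a given $Q$-coset.
- For a commuting set $\Sigma$, Ore localization $M\mapsto M_\Sigma$ at the $X_\sigma$ is exact. Conjugation by monomials in the $X_\sigma$ interpolates polynomially to automorphisms of $U(\mathfrak g)_\Sigma$. Twisting by these gives invertible functors $\Phi_\nu$, $\nu\in\mathbb C\Sigma$. They shift weights by $\nu$, and preserve the $\xi_k$ and the action of the centre.
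- For a simple cuspidal $\mathfrak l$-module $N$, there are a commuting set $\Sigma$ of roots of $\mathfrak l$ and a $\nu\in\mathbb C\Sigma$ such that $\Phi_\nu N$ contains a highest weight module.

The second fact shows that a module has finite length if it has finite-dimensional generalized weight spaces, a generalized central character and support in one coset. Indeed, choose a weight $\kappa_j$ of each possible simple subquotient. The length is at most $\sum_j\dim M^{\kappa_j}$.

**Lemma 2.1.** *All simple modules in a block have the same Levi subalgebra $\mathfrak l$.*

*Proof.* Suppose $X_{\pm\alpha}$ are injective, hence bijective, on $L$, and $X_\alpha$ is locally nilpotent on $L'$. An extension $0\to L\to M\to L'\to0$ is split by $M\to M_{\{\alpha\}}=L$. Restricted duality handles extensions in the other direction. ∎

A central character and a $Q$-coset determine at most one $\mu$. So each $\mathcal W_\mu$ is a direct summand of $\mathcal W$. An indecomposable module with a highest weight composition factor lies in some $\mathcal W_\mu$.

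**Proof that (2) implies (3).** Let $\mathcal B$ be a block and $L\in\mathcal B$ a simple module. Choose $\Sigma$ and $\nu$ for $N=L^{\mathfrak u}$ as above. Let $\mathcal W^\Sigma\subset\mathcal W$ be the abelian subcategory on which all $X_\sigma$ are bijective. By Lemma 2.1, $\mathcal B$ is a block of $\mathcal W^\Sigma$. Hence so is $\Phi_\nu\mathcal B$.

The twist of an element of $\mathfrak u$ lies in $\mathfrak u\,U(\mathfrak l)_\Sigma$, so $\mathfrak u$ kills $\Phi_\nu N\subset\Phi_\nu L$. Thus $\Phi_\nu L$ contains a highest weight vector. It follows that $\Phi_\nu\mathcal B$ is a block of $\mathcal W^\Sigma\cap\mathcal W_\mu$ for some $\mu$.

Let $\mathcal N\subset\mathcal W_\mu$ consist of the modules with no $\Sigma$-infinite composition factor. Let $L'\in\mathcal W_\mu$ be simple and not $\Sigma$-null. Then $L'_\Sigma$ has finite-dimensional weight spaces exactly when $L'$ is $\Sigma$-finite. In that case $L'_\Sigma$ has finite length and simple socle $L'$, so it lies in $\mathcal W_\mu$.

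By exactness, $\mathcal W^\Sigma\cap\mathcal W_\mu\subset\mathcal N$, and localization maps $\mathcal N$ into $\mathcal W^\Sigma\cap\mathcal W_\mu$. The inclusion is a fully faithful right adjoint to localization. So $\mathcal W^\Sigma\cap\mathcal W_\mu$ is the Serre quotient of $\mathcal N$ by the subcategory generated by the $\Sigma$-null simple modules. By (2), this is the category in (3). ∎

## 3. Recollections on sheaves

In §§3–6 the weight $\mu$ is regular. Let $G$ be the adjoint group, $\mathsf B=T\mathsf N$ the Borel subgroup of $C_+$, and $\mathsf B_C$ that of $C$. The torus $\mathbf T=T\times T$ acts on $Y=G/\mathsf N$ by $(t,t')y=tyt'^{-1}$. The coset $\mu-\rho+Q$ defines a rank one local system $\mathcal L$ on $T$, whose stabilizer in $W$ is $W'$.

For $\mathcal L'\in W\mathcal L$, let $\mathcal D(\mathcal L')$ be the constructible derived category of $Y$, equivariant for $\mathbf T$ against $\mathcal L\boxtimes\mathcal L'^{-1}$. We regard its objects as twisted $T$-equivariant complexes on $G/\mathsf B$. Put $\mathcal D=\mathcal D(\mathcal L)$. Graded Hom spaces are modules over $H^\bullet_{\mathbf T}(\mathrm{pt})=R\otimes R$. Freeness and rank refer to the left copy of $R$, and $q$ records the degree.

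The cell $\mathsf B_Cw\mathsf B/\mathsf B$ carries a nonzero twisted equivariant local system exactly when $w\mathcal L'=\mathcal L$. There is then a unique one of rank one. Write $\mathrm{IC}_{C,w}$ and $\nabla_{C,w}$ for its perverse intermediate extension and $*$-extension.

**(F0) Localization** [BB, BG]. Localization and the Riemann–Hilbert correspondence identify $\mathcal W_\mu$ with the Serre subcategory $\mathcal C\subset\operatorname{Perv}(Y)$ generated by the $\mathrm{IC}_{C,w}$, $w\in W'$. They send $L_C(w\mu)$ to $\mathrm{IC}_{C,w}$. The logarithms of the unipotent parts of monodromy along $\mathbf T$ are $\pm2\pi\sqrt{-1}\,\xi_k$ and $\pm2\pi\sqrt{-1}\,\xi'_k$, with one sign for each factor $T$.

**(F1) Convolution.** A simple reflection $t\in W$ gives a right convolution functor $K_t:\mathcal D(\mathcal L')\to\mathcal D(t\mathcal L')$, linear for the left copy of $R$.

- If $t\mathcal L'\ne\mathcal L'$, then $K_t$ is an equivalence that twists the right $R$-action by $t$. It sends the $!$-, $*$- and intermediate extensions labelled $(C,w)$ to those labelled $(C,wt)$.
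- If $t\mathcal L'=\mathcal L'$, then $K_t=\pi^*\pi_*[1]$, where $\pi:G/\mathsf B\to G/\mathsf P_t$ is the $\mathbb P^1$-bundle.

Suppose $uC_+$ is dominant for $\Delta'$. A reduced word for $u$ then crosses only non-integral walls, so it gives an equivalence $K_u:\mathcal D\to\mathcal D(u^{-1}\mathcal L)$. Every simple reflection $s$ of $W'$ equals $utu^{-1}$ for such a $u$. Put $\Theta_s=K_u^{-1}K_tK_u$. This is a self-adjoint endofunctor of $\mathcal D$.

**(F2) Kazhdan–Lusztig theory.** Let $b_v=\sum_z h_{z,v}H_z$ be the Kazhdan–Lusztig basis for $W'$, normalized by $b_s=H_s+q$. Put $x=x_C$. Then $\operatorname{Hom}^\bullet(\mathrm{IC}_{C,xv},\nabla_{C,xz})$ is free of graded rank $h_{z,v}$. Moreover, $\Theta_s\mathrm{IC}_{C,xv}$ is the direct sum of shifts of the $\mathrm{IC}_{C,xv'}$ prescribed by $b_vb_s$.

Left translation reduces (F1) and (F2) to $C=C_+$. For $\mathcal L$ of finite order, see [Lu, Ch. 1] and [LY]. The convolution formalism for arbitrary $\mathcal L$ is developed in [Sa]. The usual induction then proves (F2) in general. The functor $\Theta_s$ preserves parity of stalks and acts on their graded ranks by $b_s$. It preserves semisimple complexes because the decomposition theorem holds for all semisimple perverse sheaves [Mo].

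**(F3) Bimodules** [So1, So2]. The product $B_v\otimes_RB_s$ decomposes according to $b_vb_s$, and $-\otimes_RB_s$ is self-adjoint. The module $\operatorname{Hom}^\bullet(B_v,R_z)$ is free of graded rank $q^{\ell(z)}h_{z,v}$. Each $B_v$ is free on either side and has only scalar endomorphisms in degree zero. Finally, $R_x\otimes_R B_{w_0}\cong B_{w_0}$ is a shift of the ring $\mathcal Z=R\otimes_{R^{W'}}R$.

## 4. The equivariant Ext algebra

**Theorem 4.1.** *Sending $\mathrm{IC}_{C,w}$ to $(D,B_{C,w})$, where $C\subset D$, labels the simple objects $L_i$ of $\mathcal C$ bijectively by $I$. There is an isomorphism of graded $R\otimes R$-algebras*
$$\bigoplus_{i,j}\operatorname{Hom}^\bullet_{\mathcal D}(L_i,L_j)\cong E.$$

*Proof.* Let $\mathcal S_C$ consist of the finite direct sums of shifts of the $\mathrm{IC}_{C,w}$. For $M\in\mathcal S_C$, let $B_M$ be the corresponding sum of shifts of the $B_{C,w}$. Put $\delta_C=\mathrm{IC}_{C,x_C}$. Throughout, $C\subset D$ and $C'\subset D'$, and $n=n(D,D')$.

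*Step 1. For $M\in\mathcal S_C$ and $M'\in\mathcal S_{C'}$, the module $\operatorname{Hom}^\bullet(M,M')$ is free, and*
$$\operatorname{grk}\operatorname{Hom}^\bullet(M,M')=q^n\operatorname{grk}\operatorname{Hom}^\bullet(B_M,B_{M'}).\tag{2}$$

First let $M=\mathrm{IC}_{C,x_Cv}$ and $M'=\delta_{C'}$. Write $C'=x_{C'}uC_+$ and $z=x_C^{-1}x_{C'}$. Then $K_u\delta_{C'}$ is the skyscraper at $x_{C'}u$. The $\mathsf B_C$-orbit of this point contracts onto it. The dimension of the orbit is the number of root hyperplanes between $C$ and $C'$, which is $n+\ell(z)$. Restricting to this orbit and applying $K_u^{-1}$ gives
$$\operatorname{Hom}^\bullet(M,\delta_{C'})\cong\operatorname{Hom}^\bullet\big(M,\nabla_{C,x_{C'}}[-n-\ell(z)]\big).$$
This is free of graded rank $q^{n+\ell(z)}h_{z,v}$, in agreement with (F3).

Self-adjointness on both sides now gives the claim for $M'=\Theta_{s_k}\cdots\Theta_{s_1}\delta_{C'}$. Freeness passes to summands, and (2) follows for all $M'$ by unitriangularity.

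*Step 2. A faithful functor.*

Put $Z_D=\mathrm{IC}_{C,x_Cw_0}$. By (2), the simple objects obtained from two chambers in $D$ admit a nonzero map of degree zero. So $Z_D$ depends only on $D$. Define
$$V_D(M)=\operatorname{Hom}^\bullet(Z_D,M[\ell(w_0)]).$$
Since $h_{z,w_0}=q^{\ell(w_0)-\ell(z)}$, the computation in Step 1 shows that $V_D(\delta_{C'})$ is the bimodule $R_{x_{C'}}$, generated in degree $n$.

Let $s=utu^{-1}$ be simple in $W'$. As $b_{w_0}b_s=(q+q^{-1})b_{w_0}$, the simple object $K_uZ_D$ is a pullback along $\pi$. The projective bundle formula reads
$$\operatorname{Hom}^\bullet(\pi^*F,\pi^*F')=\operatorname{Hom}^\bullet(F,F')\otimes_{R^t}R.$$
Together with adjunction, it gives $V_D(\Theta_sM)\cong V_D(M)\otimes_RB_s$. Induction and Krull–Schmidt cancellation then give
$$V_D(M')\cong B_{M'}(-n)\qquad(M'\in\mathcal S_{C'}),\tag{3}$$
where $(-n)$ raises degrees by $n$.

Now invert all nonzero homogeneous elements of $R$. By the localization theorem, each object becomes isomorphic to its restriction to the $T$-fixed points. Only the fixed points $w\in W'$ support nonzero objects, and $Z_D$ has a stalk of rank one at each of them. So the localized $V_D$ is the sum of the localized stalk functors. It is therefore faithful and reflects isomorphisms.

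The Hom spaces in Step 1 are free, so $V_D$ is faithful on $\bigcup_{C'}\mathcal S_{C'}$ before localization. Comparing (2) and (3), it is bijective on $\operatorname{Hom}^\bullet(M,M')$ whenever $M\in\mathcal S_C$ with $C\subset D$.

*Step 3. Composition.*

In particular, $\operatorname{Hom}^\bullet(Z_D,Z_{D'})$ is a free $\mathcal Z$-module on a generator $\tau_{D,D'}$ of degree $n$. Since $V_D(\tau_{D,D'})$ is bijective, $\tau_{D,D'}$ is invertible after localization. Precomposition with it is therefore an injection $V_{D'}(M')\to V_D(M')$. For $M'\in\mathcal S_{C'}$ this injection is bijective, by (3).

For $f\in\operatorname{Hom}^\bullet(M,M')$, define $\bar f:V_D(M)\to V_{D'}(M')$ by
$$\bar f(m)\,\tau_{D,D'}=fm.$$
Then $f\mapsto\bar f$ is a bijection onto $\operatorname{Hom}^\bullet(B_M,B_{M'})$ that lowers degrees by $n$. Define $\tilde c(D,D',D'')\in\mathcal Z$ by $\tau_{D',D''}\tau_{D,D'}=\tilde c\,\tau_{D,D''}$. The definitions give
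$$\overline{gf}=\tilde c(D,D',D'')\,\bar g\bar f.\tag{4}$$
The element $\tilde c$ is nonzero. It is a scalar when $n(D,D')+n(D',D'')=n(D,D'')$.

*Step 4. The generators $\tau$ can be scaled so that $\tilde c=c$.*

Suppose $D$ and $D'$ are adjacent across $\alpha$. Choose adjacent chambers $C=x_CuC_+\subset D$ and $C'=x_CutC_+\subset D'$. Then $K_u\delta_C$ is a skyscraper. By (F1), $K_u\delta_{C'}$ is the clean extension from an affine line through the same point, with tangent weight $\pm\alpha$. The Gysin and restriction maps compose to the Euler class. Hence $\alpha\cdot\mathrm{id}$ factors as
$$\delta_C\to\delta_{C'}[1]\to\delta_C[2].$$
Apply the functors $\Theta_s$ along a reduced word for $w_0$. Then use (4) and take the component on the summand $B_{w_0}$. This shows that $\alpha$ is $\tilde c(D,D',D)$ times a degree zero endomorphism of $B_{w_0}$. Thus $\tilde c(D,D',D)\in\mathbb C^\times\alpha$.

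Fix a region $D_0$ and put $\iota_D=\tau_{D_0,D}$, with $\iota_{D_0}=\mathrm{id}$. For adjacent regions, $\tau_{D,D'}\iota_D$ is a nonzero scalar multiple of $\iota_{D'}$ if the wall is crossed away from $D_0$. It is a nonzero scalar multiple of $\alpha\iota_{D'}$ otherwise.

Composing along minimal galleries, we can scale all the $\tau_{D,D'}$ so that
$$\tau_{D,D'}\iota_D=c(D_0,D,D')\,\iota_{D'}.$$
Cancelling the $\iota$'s after localization gives
$$\tilde c(D,D',D'')=\frac{c(D_0,D,D')\,c(D_0,D',D'')}{c(D_0,D,D'')}=c(D,D',D'').$$
The last equality is checked one hyperplane at a time.

Finally, by (4), two of the simple objects are isomorphic exactly when their regions coincide and their bimodules are isomorphic. ∎

## 5. A Galois symmetry

Objects of $\mathcal C$ need not be equivariant. We therefore realize $\mathcal C$ as a quotient of an equivariant category.

Let $y_1,\dots,y_{2r}$ be the characters $(\omega_k,0)$ followed by the characters $(0,\omega_k)$. They identify $\mathbf T$ with $\mathbb G_m^{2r}$. Let $\mathbf T$ act diagonally on $Y'=Y\times\mathbb A^{2r}$. All these data have split forms over $\mathbb Q$.

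Let $\mathcal D'$ be the twisted equivariant derived category of $Y'$, with the same twist as $\mathcal D$. We allow stratifications that are defined over $\mathbb Q$ and are stable under $\mathbf T$ and under scaling of each coordinate of $\mathbb A^{2r}$. For $J\subset\{1,\dots,2r\}$, put
$$L_{i,J}=L_i\boxtimes\mathbb C_{\mathbb A^J}[|J|].$$
Let $\mathcal C'$ be the Serre subcategory of the perverse heart generated by these simple objects. The monodromy [Ve] for scaling the $k$-th coordinate is unipotent on $\mathcal C'$. Its logarithm $N_k$ lies in the centre of $\mathcal C'$.

**Proposition 5.1.** *There is a $\mathbb C$-linear triangulated autoequivalence $\Psi$ of $\mathcal D'$ such that*
$$\Psi L_{i,J}\cong L_{i,J},\qquad\Psi(y_kf)=\tfrac12y_k\Psi(f),\qquad\Psi(N_k|_F)=2N_k|_{\Psi F}$$
*for all graded morphisms $f$ and all $F\in\mathcal C'$.*

*Proof.* In any bounded range of degrees, the equivariant category is computed on one variety [BL]:
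$$\bar Y=(Y'\times P)/\mathbf T,\qquad P=(\mathbb A^m\setminus0)^{2r},\quad m\gg0.$$
Twisted sheaves on $\bar Y$ are sheaves on $Y'\times P$ that are locally constant on $\mathbf T$-orbits, with prescribed scalar monodromy $\chi:\pi_1(\mathbf T)\to\mathbb C^\times$. This definition makes sense over any coefficient field.

*Change of coefficients.* Fix a non-principal ultrafilter on the odd primes. The ultraproduct of the fields $\overline{\mathbb F}_p$ is algebraically closed, of characteristic zero and of cardinality continuum. Identify it with our coefficient field $\mathbb C$. Write $\chi$ as the ultraproduct of characters $\chi_p$ with values in $\overline{\mathbb F}_p^\times$.

Call a sequence $(F_p)$ of $\chi_p$-twisted complexes *bounded* if its members are constructible for one stratification, with uniformly bounded cohomological degrees and stalk dimensions. We claim that bounded sequences, with the ultraproducts of the Hom spaces, form a category equivalent to the category of $\chi$-twisted complexes.

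To see this, choose a finite semialgebraic triangulation of a compactification of $\bar Y$, compatible with the boundary and the strata. Twisted complexes constructible for this triangulation form the bounded derived category of a twisted incidence algebra of the poset of simplices in $\bar Y$. This is the argument of [KS, §8.1], with the torsor trivialized on open stars.

The structure constants of this algebra are the values of the monodromy character on a fixed $\pi_1(\mathbf T)$-valued cocycle. So the algebra for $\chi$ is the ultraproduct of the algebras for $\chi_p$. These algebras have the same dimension, and their global dimensions are bounded by the length of the poset. Bounded sequences are therefore represented by complexes of projectives of uniformly bounded size. Complexes, maps and homotopies are then given by finitely many matrices, and the claim follows from Łoś's theorem.

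On sheaves, the equivalence is given by sheafifying the ultraproduct of the spaces of sections. So it is independent of the triangulation. It commutes with pullbacks, stalks, costalks, Chern classes and monodromy. In particular, it passes to the equivariant categories.

*The symmetry modulo $p$.* Choose $\sigma_p\in\operatorname{Aut}(\mathbb C)$ that squares the roots of unity of $p$-power order and fixes those of order prime to $p$. It acts on the schemes above through their $\mathbb Q$-structures.

The character $\chi_p$ has finite order $d$, prime to $p$. Let $\mathbf T$ act on $Y'\times P$ through its $d$-th power map. The quotient stack is a gerbe over $\bar Y$, banded by the $d$-torsion of $\mathbf T$. The $\chi_p$-twisted sheaves are the sheaves on this gerbe on which the band acts by one fixed character. The automorphism $\sigma_p$ fixes that character.

With coefficients $\overline{\mathbb F}_p$, the étale and analytic constructible categories agree [BBD, §6.1]. So $\sigma_p$ induces an $\overline{\mathbb F}_p$-linear autoequivalence $\Psi_p$, compatibly for all $m$. It preserves constructibility, ranks, and the degrees of stalks and costalks along strata defined over $\mathbb Q$.

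Unipotent monodromy is canonically an action of $\mathbb Z_p(1)$, and Chern classes lie canonically in $H^2(-,\mathbb F_p(1))$. Replacing $\sigma_p$ by its inverse if necessary, $\Psi_p$ therefore squares unipotent monodromy operators and halves the classes $y_k$.

*Conclusion.* The $\Psi_p$ preserve bounded sequences, so they define $\Psi$. The last two formulas follow from the preceding paragraph. The object $L_{i,J}$ is characterized by stalk and costalk bounds, together with its restriction to an affine cell defined over $\mathbb Q$. That restriction is the unique twisted local system of rank one on the cell. Hence $\Psi L_{i,J}\cong L_{i,J}$. ∎

## 6. Regular central characters

We prove part (1) of the Main Theorem. Write $a,b$ for pairs $(i,J)$, and put $E'=\bigoplus\operatorname{Hom}^\bullet(L_a,L_b)$. Theorem 4.1 and the Thom isomorphism give
$$E'\big((i,J),(j,J')\big)=E(i,j)\,\theta_{J,J'},\qquad\deg\theta_{J,J'}=|J\triangle J'|.$$
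Here $\theta_{J,J'}$ is a product of restriction classes $\theta_k^-$, which remove $k$ from $J$, and Gysin classes $\theta_k^+$, which add it. These classes have degree one and supercommute with $E$. Classes with different $k$ anticommute, and $\theta_k^\pm\theta_k^\mp=y_k$ wherever the composite is defined.

*Step 1. For suitable isomorphisms $\Psi L_a\cong L_a$, the functor $\Psi$ acts on $E'^m$ by $2^{-m/2}$.*

Choose any such isomorphisms, and put $\phi(f)=2^{\deg f/2}\Psi(f)$. This is a graded $R\otimes R$-linear automorphism of $E'$.

Let $o$ be the index of the object $Z_D\boxtimes\mathbb C_{\{0\}}$, for some region $D$. For $a=(i,J)$, the bimodule $E'(o,a)$ is a shift of $B_i$, by (3). So $\phi$ acts on it by a scalar $\gamma_a$.

The left $E'$-module $\bigoplus_aE'(o,a)$ is faithful, because $V_D$ is faithful and each $y_k$ acts injectively on each $B_i$. Applying $\phi$ to products $fg$ with $g\in E'(o,a)$ therefore gives $\phi(f)=\gamma_b\gamma_a^{-1}f$ for $f\in E'(a,b)$. Rescaling the isomorphisms makes $\phi$ the identity.

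*Step 2. The category $\mathcal C'$ is described by a quadratic algebra.*

The length category $\mathcal C'$ has finitely many simple objects and finite-dimensional $\operatorname{Ext}^1$ groups. So it is the category of finite-dimensional continuous modules over a complete basic algebra $\Lambda'$. Its radical $\mathfrak r$ satisfies $\mathfrak r/\mathfrak r^2=(E'^1)^*$.

Transport of structure along $\Psi$ gives an automorphism of $\Lambda'$ fixing the vertex idempotents. By Step 1 it acts on $\mathfrak r/\mathfrak r^2$ by $\sqrt2$, hence on $\mathfrak r^d/\mathfrak r^{d+1}$ by $2^{d/2}$. Its eigenspaces identify $\Lambda'$ with the completion of a graded quiver algebra $A'$ with arrows in degree one. By Proposition 5.1, each $N_k$ is homogeneous of degree two.

The minimal relations of degree $d$ are dual to the $2^{-d/2}$-eigenspace of $\Psi$ in $\bigoplus\operatorname{Ext}^2_{\mathcal C'}(L_a,L_b)$. Since $\mathcal C'$ is a Serre subcategory of a heart, this sum embeds in $E'^2$ [BBD, 3.1.17]. By Step 1, only $d=2$ occurs. So $A'$ is quadratic, with relations dual to the Yoneda product $E'^1\otimes E'^1\to E'^2$.

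*Step 3. Passing to $\mathcal C$.*

Let $a_k$ and $b_k$ be the sums of the arrows dual to the classes $\theta_k^-$ and $\theta_k^+$. The relations of $A'$ are the coefficients of
$$\Big(\partial+\sum_k(\theta_k^-\otimes a_k+\theta_k^+\otimes b_k)\Big)^2=0.$$
They say that $a_k$ and $b_k$ commute with all $a_f$ and with $a_l,b_l$ for $l\ne k$, and that
$$\partial^2=\sum_{k=1}^{2r}y_k\otimes z_k,\qquad z_k:=-(a_kb_k+b_ka_k).\tag{5}$$
Identify $\mathbb C[z_1,\dots,z_{2r}]$ with $S$ by $z_k=\xi_k$ and $z_{r+k}=-\xi'_k$. Then (5) is (1).

Let $\Pi$ be the tensor product of $2r$ path algebras of the quiver $\bullet\rightleftarrows\bullet$, generated by the $a_k,b_k$. We have shown that $A'=A\otimes_S\Pi$. Let $\epsilon$ be the idempotent of the full set $J_0=\{1,\dots,2r\}$. Then $\epsilon\Pi\epsilon=S$, so $\epsilon A'\epsilon=A$.

On the other hand, twisted equivariant perverse sheaves on $Y\times\mathbb G_m^{2r}$ are just perverse sheaves on $Y\times\{1\}$. Restriction thus gives an exact functor $\mathcal C'\to\mathcal C$. It kills exactly the simple objects $L_{i,J}$ with $J\neq J_0$.

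The direct image $j_*$ along this affine open embedding is exact. It sends $L_i$ to $L_i\boxtimes j_*\mathbb C[2r]$, which lies in $\mathcal C'$. So $j_*$ is a fully faithful right adjoint to restriction, and $\mathcal C$ is the corresponding Serre quotient of $\mathcal C'$. Hence
$$\mathcal W_\mu\simeq\mathcal C\simeq\epsilon A'\epsilon\text{-nil}=A\text{-nil}.$$

*Step 4. The action of $S$.*

Set all coordinates except the $k$-th equal to 1, and take unipotent nearby and vanishing cycles in the $k$-th. These are exact functors $\mathcal C'\to\mathcal C$. Followed by the vertex functor $i$ of $\mathcal C$, they are the vertex functors $(i,J_0)$ and $(i,J_0\setminus k)$ of $\mathcal C'$. The natural maps $\mathrm{can}$ and $\mathrm{Var}$ thus define elements of $\mathfrak r$ whose product is $N_ke_{i,J_0}$.

Modulo $\mathfrak r^2$, these elements are multiples of $a_k$ and $b_k$. The multiples are computed on external products of $L_i$ with the two length two sheaves $j_!\mathbb C[1]$ and $j_*\mathbb C[1]$ on $\mathbb A^1$. They are therefore nonzero and independent of $i$ and $k$. Since $N_k$ is homogeneous, $N_k\epsilon$ is a nonzero multiple of $z_k\epsilon$, with the same constant for all $k$.

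By equivariance, $N_k$ is minus the logarithm of the unipotent monodromy on $Y$ along the $k$-th factor of $\mathbf T$. By (F0), there is thus a constant $\gamma\ne0$ such that $z_k$ acts on $\mathcal W_\mu$ as $\gamma\xi_k$, and $z_{r+k}$ acts as $\pm\gamma\xi'_k$, with one common sign.

To find the sign, deform the highest weight of the simple Verma module $L_{C_+}(\mu)$ to first order. On the resulting self-extensions, $\xi_k=\xi'_k$, and these operators are not all zero. Their vertex has bimodule $R$ and carries no loops. So (5) gives $z_{r+k}=-z_k$ on them, and the sign is minus. Composing with a grading automorphism of $A$ makes $\gamma=1$. This proves part (1). ∎

## 7. Singular central characters

We prove part (2). Let $\mu$ be antidominant and put $\lambda=\mu-2\rho$. Then $\lambda$ is regular and antidominant, with the same $\Delta'$ and hence the same algebra $A$.

Let $\widetilde{\mathcal W}_\mu$ be the category of modules in $\mathcal W_\mu$ equipped with an extension of the $S^\Gamma$-action to $S$. These are modules over $U(\mathfrak g)\otimes_{Z(\mathfrak g)}\operatorname{Sym}\mathfrak h$.

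We use the singular localization theorem [BG, §1]. Global sections from monodromic $D$-modules with generalized parameter $\mu$ to modules over this algebra form an exact functor with a fully faithful left adjoint. Tensoring with a line bundle identifies the parameters $\lambda$ and $\mu$. Both functors preserve the finite length categories generated by highest weight modules.

So translation to the wall exhibits $\widetilde{\mathcal W}_\mu$ as an $S$-linear Serre quotient of $\mathcal W_\lambda$. It sends $L_C(w\lambda)$ to $L_C(w\mu)$ if $x_C^{-1}w$ is shortest in its coset modulo $\Gamma$, and to zero otherwise [Hu, 7.9].

Let $\Lambda$ be the complete basic algebra of $\mathcal W_\mu$, and let $\Omega$ be the completion of $eAe$. Part (1) gives an isomorphism of $S$-algebras
$$\Omega\cong\Lambda\otimes_{S^\Gamma}S.\tag{6}$$
The right side carries a semilinear action of $\Gamma$. This action is trivial modulo $(\xi')$ and has invariants $\Lambda$. It remains to compare it with the grading.

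Extension groups between simple objects of $\mathcal W$ are finite-dimensional. Indeed, one can resolve by finite sums of modules $U(\mathfrak g)\otimes_{U(\mathfrak h)}\mathbb C_\kappa$. So the quotients of $\Omega$ by powers of its radical are finite-dimensional, and $\operatorname{Aut}\Omega$ is a pro-algebraic group.

Let $\mathbb G_m$ act on $S$ and $\Omega$ by the grading. Let $\mathcal G\subset\operatorname{Aut}\Omega\times\Gamma\times\mathbb G_m$ be the closed subgroup of triples $(g,\gamma,z)$ such that

- $g$ is semilinear for the automorphism $(\gamma,z)$ of $S$, and
- $g$ acts as $z$ on $\Omega/(\xi')$.

The grading and (6) show that $\mathcal G\to\Gamma\times\mathbb G_m$ is surjective. Its kernel $\mathcal G_0$ fixes the image of $S$ and acts trivially modulo $(\xi')$. Hence $\mathcal G_0$ acts trivially on $\Omega/\operatorname{rad}\Omega$ and unipotently on $\operatorname{rad}\Omega/\operatorname{rad}^2\Omega$. So it is pro-unipotent.

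By the Levi–Mostow theorem for pro-algebraic groups [HM], the surjection splits. Moreover, any two splittings over a reductive subgroup of $\Gamma\times\mathbb G_m$ are conjugate under $\mathcal G_0$.

Conjugate a splitting so that its restriction to $\mathbb G_m$ is the grading action. Its restriction to $\Gamma$ is then a graded action on $eAe$ of the required kind. Conversely, any such action is a splitting over $\Gamma$. It is therefore conjugate, by an $S$-linear automorphism, to the action coming from (6). So the completion of $(eAe)^\Gamma$ is isomorphic to $\Lambda$ as an $S^\Gamma$-algebra.

This proves part (2). With §2, the Main Theorem is proved. ∎

**Proof of the Corollary.** Rescaling each non-integral root $\alpha$ by a scalar $t_\alpha$ does not change $E$ up to isomorphism. One compensates by rescaling $E(i,j)$ by the product of the $\sqrt{t_\alpha}$ over the hyperplanes separating $D_i$ from $D_j$. So $A$ depends only on $W\supset W'$, and (b) follows from part (2).

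For fixed $\mathfrak g$ there are finitely many pairs $(W',\Gamma)$, and finitely many choices of $e_{\rm fin}$ and $e_\infty$ for each. All the constructions preserve the grading. This gives (a). Setting $\xi=\xi'=0$ in (1) gives (c). ∎

## References

[BB] A. Beilinson, J. Bernstein, *A proof of Jantzen conjectures*, Adv. Soviet Math. 16 (1993).

[BBD] A. Beilinson, J. Bernstein, P. Deligne, *Faisceaux pervers*, Astérisque 100 (1982).

[BG] A. Beilinson, V. Ginzburg, *Wall-crossing functors and D-modules*, Represent. Theory 3 (1999).

[BGS] A. Beilinson, V. Ginzburg, W. Soergel, *Koszul duality patterns in representation theory*, J. Amer. Math. Soc. 9 (1996).

[BKLM] D. Britten, O. Khomenko, F. Lemire, V. Mazorchuk, *Complete reducibility of torsion free $C_n$-modules of finite degree*, J. Algebra 276 (2004).

[BL] J. Bernstein, V. Lunts, *Equivariant sheaves and functors*, Lecture Notes in Math. 1578 (1994).

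[BLPPW] T. Braden, A. Licata, C. Phan, N. Proudfoot, B. Webster, *Localization algebras and deformations of Koszul algebras*, Selecta Math. 17 (2011).

[BM] P. Boixeda Alvarez, C. Morton-Ferguson, *Weight modules and gluing of sheaves on the flag variety*, arXiv:2509.25156.

[Fe] S. Fernando, *Lie algebra modules with finite-dimensional weight spaces I*, Trans. Amer. Math. Soc. 322 (1990).

[GS1] D. Grantcharov, V. Serganova, *Category of $\mathfrak{sp}(2n)$-modules with bounded weight multiplicities*, Mosc. Math. J. 6 (2006).

[GS2] D. Grantcharov, V. Serganova, *Cuspidal representations of $\mathfrak{sl}(n+1)$*, Adv. Math. 224 (2010).

[GS3] D. Grantcharov, V. Serganova, *On weight modules of algebras of twisted differential operators on the projective space*, arXiv:1306.3673.

[HM] G. Hochschild, G. D. Mostow, *Pro-affine algebraic groups*, Amer. J. Math. 91 (1969).

[Hu] J. Humphreys, *Representations of semisimple Lie algebras in the BGG category $\mathcal O$*, AMS, 2008.

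[It] K. Ito, *On a torsion analogue of the weight-monodromy conjecture*, arXiv:2008.11905.

[KS] M. Kashiwara, P. Schapira, *Sheaves on manifolds*, Springer, 1990.

[Lu] G. Lusztig, *Characters of reductive groups over a finite field*, Princeton, 1984.

[LY] G. Lusztig, Z. Yun, *Endoscopy for Hecke categories, character sheaves and representations*, Forum Math. Pi 8 (2020); revised version arXiv:1904.01176.

[Ma] O. Mathieu, *Classification of irreducible weight modules*, Ann. Inst. Fourier 50 (2000).

[Mo] T. Mochizuki, *Asymptotic behaviour of tame harmonic bundles and an application to pure twistor D-modules*, Mem. Amer. Math. Soc. 185 (2007).

[MS1] V. Mazorchuk, C. Stroppel, *Cuspidal $\mathfrak{sl}_n$-modules and deformations of certain Brauer tree algebras*, Adv. Math. 228 (2011).

[MS2] V. Mazorchuk, C. Stroppel, *Blocks of the category of cuspidal $\mathfrak{sp}_{2n}$-modules*, Pacific J. Math. 251 (2011).

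[Sa] C. Sandvik, *Endoscopy for modular Hecke categories*, arXiv:2508.10214.

[So1] W. Soergel, *Kategorie $\mathcal O$, perverse Garben und Moduln über den Koinvarianten zur Weylgruppe*, J. Amer. Math. Soc. 3 (1990).

[So2] W. Soergel, *Kazhdan–Lusztig-Polynome und unzerlegbare Bimoduln über Polynomringen*, J. Inst. Math. Jussieu 6 (2007).

[SW] T. Silverthorne, B. Webster, *Gelfand–Tsetlin modules: canonicity and calculations*, arXiv:2011.06029.

[Ve] J.-L. Verdier, *Spécialisation de faisceaux et monodromie modérée*, Astérisque 101–102 (1983).
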